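\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\def\co{\colon\thinspace}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\vol}{\operatorname{vol}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\title{\bf On Lipschitz co-Hopfian nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a Lie algebra condition under which a finitely generated torsion free
nilpotent group has no injective Lipschitz map into a proper subgroup.
Every finitely generated torsion free nilpotent group is a retract of one
that satisfies the condition. Consequently, two lattices in the same connected
Lie group need not be bi-Lipschitz equivalent.
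\end{abstract}

\section{Introduction}

Let us say that a finitely generated group $G$, with a word metric, is
{\it Lipschitz co-Hopfian} if no injective Lipschitz map $G\to G$ takes values
in a proper subgroup. Homomorphisms are Lipschitz, so such a group is co-Hopfian.
It also fails to be bi-Lipschitz equivalent to any proper subgroup of finite
index, although it is quasi-isometric to all of them.

The comparison of these two equivalence relations goes back to
Gromov~\cite{Gro2}. They agree for nonamenable groups~\cite{Why}.
Dymarz~\cite{Dym} showed that they differ for lamplighter groups;
see~\cite{DPT} for finitely presented examples and~\cite{GT} for a general
framework. These examples have exponential growth and are not lattices in
connected Lie groups. Euclidean spaces~\cite{BK1, McM} and simply connected
nilpotent Lie groups~\cite{DKLL} of dimension at least $2$ contain
separated nets that are not bi-Lipschitz equivalent, but the exotic nets
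constructed there are not subgroups. Burago and Kleiner~\cite{BK2} asked
whether any two cocompact lattices in one connected Lie group are
bi-Lipschitz equivalent. We show that the answer is no. To my knowledge the
question was open, even for a nilpotent group and a subgroup of finite index.

As in~\cite{Bel}, an {\it $\mathcal F$-group} is a finitely generated torsion free
nilpotent group. By Mal'cev~\cite{Mal}, it is a lattice in a unique simply connected
nilpotent Lie group, whose dimension is called its {\it rank}.
Belegradek~\cite{Bel} characterized the co-Hopfian $\mathcal F$-groups by
the determinants of Lie algebra automorphisms. Cornulier~\cite{Cor} and
Der\'e~\cite{Der} showed that the property depends only on the real Lie algebra.
The difficulty with a metric version is that the asymptotic cone of a nilpotent
group always has dilations. Thus Pansu's theorem~\cite{Pan} by itself cannot
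prevent a Lipschitz map from expanding volume.

Our condition records how the Lie algebra degenerates to that of the cone.
Let $L$ be a real nilpotent Lie algebra of class $c$. Write
$L=V_1\oplus\dots\oplus V_c$ so that $V_j\oplus\dots\oplus V_c$ is the $j$th term
of the lower central series, and let $\delta_s$ act on $V_j$ as multiplication
by $s^j$. The bracket
\[ [U,V]_s=\delta_s[\delta_s^{-1}U,\delta_s^{-1}V] \]
is polynomial in $s$. It defines Lie algebras $L_s$ that are isomorphic to $L$ for
$s\ne0$, while $L_0$ is the associated graded algebra.
Let $d_s$ be the Chevalley--Eilenberg differential of $L_s$ on $\Lambda L^*$,
so that $d_s\lambda(U,V)=-\lambda([U,V]_s)$ for $\lambda\in L^*$.

Let $L'$ be a second such algebra. We call a graded homomorphism
$A\co L_0\to L_0'$ {\it liftable} if for all small $s>0$ there are linear maps
$T_s\co\Lambda^k L'^*\to\Lambda^k L^*$, $k\ge0$, with
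\[ d_sT_s=T_sd'_s \qquad\text{and}\qquad \lim_{s\to0}T_s=A^*. \]
The maps $T_s$ are not required to be multiplicative.
Compositions of liftable maps are liftable, and so are inverses of liftable
isomorphisms. A homomorphism $\Phi\co L\to L'$ induces the liftable map
$\lim_{s\to0}\delta_s\Phi\delta_s^{-1}$. Taking $\Phi$ to be the identity shows that
the choice of the $V_j$ is immaterial. We say that $L$ is {\it volume rigid} if
$|\det A|=1$ for every liftable automorphism $A$ of $L_0$.

\begin{thm}\label{main}
Let $N$ be a simply connected nilpotent Lie group with Lie algebra $L$, and let
$G_1$, $G_2$ be lattices in $N$ of covolumes $v_1$, $v_2$.\newline
{\rm(1)} If $|\det\Phi|\neq1$ for some automorphism $\Phi$ of $L$, then $G_1$ and
$G_2$ are bi-Lipschitz equivalent.\newline
{\rm(2)} Suppose that $L$ is volume rigid. Then an injective Lipschitz map
$G_1\to G_2$ exists if and only if $v_1\ge v_2$, and the two lattices are
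bi-Lipschitz equivalent if and only if $v_1=v_2$. Every lattice in $N$ is
Lipschitz co-Hopfian.
\end{thm}

Part (1) is elementary and is included for comparison. Part (2) applies to many groups.

\begin{thm}\label{exist}
There are $\mathcal F$-groups $G$ with volume rigid Lie algebra of each of the
following kinds.\newline
{\rm(1)} $G$ has two generators and any given rank $n\ge9$.\newline
{\rm(2)} $G$ retracts onto any given $\mathcal F$-group of class $c$, and has class
$\max\{c,3\}$.\newline
Two finite index subgroups of such a group are bi-Lipschitz equivalent if and
only if they have the same index.
\end{thm}

Theorem~\ref{exist} is deduced from Theorem~\ref{main} in
Sections~\ref{sec: fil} and~\ref{sec: ret}. Theorem~\ref{main} is proved in
Section~\ref{proofs}, where we show that every coarsely Lipschitz map of
nilpotent Lie groups has a liftable tangent map at infinity.
In Section~\ref{sec: qi} we prove that any finitely generated group
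quasi-isometric to one of our examples is again Lipschitz co-Hopfian.

Three known ideas enter the proof. Averaging over the translates of a map to
compare cohomology is due to Shalom~\cite{Sha} and Sauer~\cite{Sau};
see~\cite{MuST} for recent related work. The ergodic form of Pansu's theorem is
due to Austin~\cite{Aus} and Cantrell~\cite{Can}. Smoothing by centers of
mass~\cite{BuK} was used to pull back forms on Carnot groups by Kleiner,
M\"uller and Xie~\cite{KMX}. What we add is that smoothing at scale $1/s$ and then
averaging produces an {\it exact} chain map for $d_s$. The exactness lets us see
terms of order $s^r$ in the bracket, however slowly the rescaled maps converge.

\section{Filiform Lie algebras}\label{sec: fil}

Let $\partial_s$ be the transpose of $d_s$, that is,
\[ \partial_s(U_1\wedge\dots\wedge U_k)=\sum_{i<j}(-1)^{i+j}[U_i,U_j]_s\wedge
U_1\wedge\dots\widehat{U_i}\dots\widehat{U_j}\dots\wedge U_k. \]
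We use liftability only through the next lemma.

\begin{lem}\label{test}
Let $\alpha_s,\gamma_s\in\Lambda L^*$ and $\sigma_s,\tau_s\in\Lambda L$ be polynomial in
$s$, and suppose that $d_s\alpha_s=s^r\gamma_s$ and $\partial_s\sigma_s=s^r\tau_s$.
Then every liftable automorphism $A$ of $L_0$ satisfies
\[ \langle\gamma_0,A\sigma_0\rangle=\langle\alpha_0,A\tau_0\rangle. \]
In particular, if $\sigma_0$ and $\tau_0$ are eigenvectors of $A$ and
$\langle\alpha_0,\tau_0\rangle\ne0$, then their eigenvalues are equal.
\end{lem}
\begin{proof}
For small $s>0$ we have
\[ s^r\langle T_s\gamma_s,\sigma_s\rangle=\langle d_sT_s\alpha_s,\sigma_s\rangle
=s^r\langle T_s\alpha_s,\tau_s\rangle. \]
Divide by $s^r$ and let $s\to0$. For the last assertion, compare the resulting
identity with the one for $A=1$.
\end{proof}

This already gives a general criterion.

\begin{cor}
Suppose that $L$ and $L_0$ have different Betti numbers. Suppose also that for
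each graded automorphism of $L_0$, all complex eigenvalues on $V_1$ have the same
absolute value. Then $L$ is volume rigid.
\end{cor}
\begin{proof}
View $d_s$ as a matrix over $\R[s]$. Its rank is the same for all complex $s\ne0$
and drops at $s=0$. Hence in some degree its Smith normal form has an entry $s^r$
with $r\ge1$. This provides data as in Lemma~\ref{test} with
$\langle\gamma_0,\sigma_0\rangle\ne0$.

Give $V_j$ and $V_j^*$ weight $j$. The coefficient of $s^k$ in $d_s$ lowers weight by
$k$, and that in $\partial_s$ raises it by $k$. Passing to homogeneous components,
we may therefore assume that $\alpha_0,\tau_0$ have weight $w$ and that
$\gamma_0,\sigma_0$ have weight $w-r$.

Let $A$ be liftable, with eigenvalues of absolute value $\lambda$ on $V_1$.
Its eigenvalues in weight $j$ have absolute value $\lambda^j$. The nonzero sequence
$\langle\gamma_0,A^k\sigma_0\rangle=\langle\alpha_0,A^k\tau_0\rangle$, $k\ge0$, is an
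exponential polynomial in $k$ whose bases have absolute value both
$\lambda^{w-r}$ and $\lambda^w$. So $\lambda=1$.
\end{proof}

For explicit examples it is easier to apply the lemma directly.
Fix $m\ge7$ and let $L$ have basis $X,Y_0,\dots,Y_m$ with
\begin{equation}\label{fil}
[X,Y_i]=Y_{i+1}\quad(i\ge0),\qquad [Y_0,Y_i]=Y_{i+3}+Y_{i+4}\quad(i\ge1).
\end{equation}
Here $Y_j=0$ for $j>m$, and $Y_1,\dots,Y_m$ commute. The Jacobi identity holds because
$\operatorname{ad}X$ and $\operatorname{ad}Y_0$ commute on the span of
$Y_1,\dots,Y_m$.

\begin{prop}\label{prop: fil}
The Lie algebra \eqref{fil} is volume rigid.
\end{prop}
\begin{proof}
Take $X\in V_1$ and $Y_i\in V_{i+1}$. Then $[X,Y_i]_s=Y_{i+1}$, and
$[Y_0,Y_i]_s=s^2Y_{i+3}+s^3Y_{i+4}$ for $i\ge1$. A graded automorphism $A$ of $L_0$
preserves the centralizer of $[L_0,L_0]$, which is spanned by the $Y_i$.
Hence there are nonzero reals $a,b$ with
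\[ AX\in aX+\R Y_0,\qquad AY_i=a^ibY_i. \]
Suppose that $A$ is liftable. We show that $a=b=1$.

Let $x,y_0,\dots,y_m$ be the dual basis. In the rest of this proof we omit wedge
signs. Let $D_k$ be the degree zero derivation of the algebra generated by the
$y_i$ that sends $y_i$ to $y_{i-k}$, where $y_j=0$ for $j<0$. On this algebra
\[ d_s\omega=-x\,D_1\omega-s^2y_0\,D_3\omega-s^3y_0\,D_4\omega. \]

First put $\alpha=y_0y_7-y_1y_6+y_2y_5-y_3y_4$. Then $D_1\alpha=0$,
$y_0D_3\alpha=0$ and $y_0D_4\alpha=-2y_0y_1y_2$, so $d_s\alpha$ is divisible by $s^3$.
We also have
\begin{gather*}
\partial_s(Y_0Y_1Y_2)=s^2(Y_2Y_4-Y_1Y_5)+s^3(Y_2Y_5-Y_1Y_6),\\
\partial_s(XY_2Y_3)=-Y_2Y_4,\qquad \partial_s(XY_1Y_4)=-Y_2Y_4-Y_1Y_5.
\end{gather*}
Thus $\sigma_s=Y_0Y_1Y_2+s^2(2XY_2Y_3-XY_1Y_4)$ satisfies
$\partial_s\sigma_s=s^3\tau$, where $\tau=Y_2Y_5-Y_1Y_6$.
Since $\langle\alpha,\tau\rangle=2$, Lemma~\ref{test} gives $a^3b^3=a^7b^2$, that is,
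$b=a^4$.

Next put
\[ \beta=-y_0y_3y_6+2y_0y_4y_5+y_1y_2y_6-y_1y_3y_5+y_2y_3y_4. \]
Then $D_1\beta=0$, so $d_s\beta$ is divisible by $s^2$. For $\sigma=Y_0Y_1Y_2Y_3$ we have
$\partial_s\sigma=s^2\tau_s$ with
\[ \tau_0=-Y_2Y_3Y_4+Y_1Y_3Y_5-Y_1Y_2Y_6. \]
Since $\langle\beta,\tau_0\rangle=-3$, Lemma~\ref{test} gives $a^6b^4=a^9b^3$, that is,
$b=a^3$. Therefore $a=b=1$ and $\det A=1$.
\end{proof}

Recall that in a nilpotent Lie algebra with a rational structure, the exponentials
of finitely many rational elements that generate the algebra generate a
lattice~\cite{Mal}. So $\exp X$ and $\exp Y_0$ generate an $\mathcal F$-group of rank
$m+2$ with Lie algebra \eqref{fil}. This gives the groups of
Theorem~\ref{exist}(1). The last sentence of Theorem~\ref{exist} is immediate from
Theorem~\ref{main}(2).

\section{$\mathcal F$-groups with prescribed retracts}\label{sec: ret}

Let $\mathfrak k$ be any real nilpotent Lie algebra. Choose $m\ge4$ and linear forms
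$u_i$, $i\in\Z/m$, that span the annihilator of $[\mathfrak k,\mathfrak k]$ in
$\mathfrak k^*$. For $i\in\Z/m$ let $\mathfrak e_i$ be the Engel algebra, with basis
$X_i,Y_i,W_i,Z_i$ and nonzero brackets $[X_i,Y_i]=W_i$, $[X_i,W_i]=Z_i$.
Denote the dual basis by $x_i,y_i,w_i,z_i$, and extend all these forms by zero to
$\mathfrak k\oplus\bigoplus_i\mathfrak e_i$. Let $L$ be this vector space with the bracket
\begin{equation}\label{gadget}
[U,V]=[U,V]_\oplus+\sum_i\omega_i(U,V)Z_i,\qquad
\omega_i=x_{i+2}\wedge(x_{i+1}+y_{i-1})+x_{i+3}\wedge u_i,
\end{equation}
where $[\ ,\ ]_\oplus$ is the bracket of the direct sum.

The $Z_i$ are central, and the $\omega_i$ vanish when one argument lies in the
derived algebra of the direct sum. Hence
$[[U,V],W]=[[U,V]_\oplus,W]_\oplus$. It follows that $L$ is a Lie algebra with the same
lower central series as the direct sum. Moreover, $\mathfrak k$ is a subalgebra
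of $L$, and the projection $L\to\mathfrak k$ is a homomorphism.

\begin{prop}\label{prop: ret}
The Lie algebra \eqref{gadget} is volume rigid.
\end{prop}
\begin{proof}
Choose the $V_j$ summand by summand, with $X_i,Y_i\in V_1$, $W_i\in V_2$ and
$Z_i\in V_3$. In $L_s$ the sum in \eqref{gadget} is multiplied by $s$. So
$L_0=\mathfrak k_0\oplus\bigoplus_i\mathfrak e_i$ as a Lie algebra.

Let $D$ be a graded derivation of $L_0$, and let $U\in V_1$ lie in a summand other
than $\mathfrak e_j$. For $V\in\mathfrak e_j$ the two terms of $[DU,V]_0+[U,DV]_0=0$ lie in
different summands. So the $\mathfrak e_j$-component of $DU$ is central in
$\mathfrak e_j$. It lies in $V_1$, and hence is zero. Thus $D$ preserves the kernel of
each projection $L_0\to\mathfrak e_j$.

Now let $A$ be a liftable automorphism. The group of graded automorphisms has
finitely many components, so after passing to a power we may assume that $A$ is in
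the identity component. Then $A$ preserves these kernels and their intersection
$\mathfrak k_0$. It induces a graded automorphism of each $\mathfrak e_j$, which preserves
the centralizer of $W_j$. Therefore
\[ A^*x_j=a_jx_j,\qquad A^*y_j\in b_jy_j+\R x_j,\qquad A^*z_j=a_j^2b_jz_j \]
for some nonzero reals $a_j,b_j$.

We have $d_s(x_i\wedge z_i)=s\,x_i\wedge\omega_i$. Let $U,V\in V_1$ be such that
$X_i,U,V$ lie in three different summands. Then $\partial_s(X_i\wedge U\wedge V)=s\tau$
for some $\tau$. Lemma~\ref{test} gives
$a_i\,\omega_i(AU,AV)=a_i^3b_i\langle x_i\wedge z_i,\tau\rangle$. Comparing with the case
$A=1$, we get
\begin{equation}\label{rel}
\omega_i(AU,AV)=a_i^2b_i\,\omega_i(U,V).
\end{equation}
Since $m\ge4$, we may take $(U,V)$ to be $(X_{i+2},X_{i+1})$ or $(X_{i+2},Y_{i-1})$.
This yields
\[ a_{i+2}a_{i+1}=a_i^2b_i=a_{i+2}b_{i-1}\qquad\text{for all }i. \]
So $b_i=a_{i+2}$, and then $a_{i+1}=a_i^2$. Hence $a_i^{2^m}=a_i$, and
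$a_i=b_i=1$ for all $i$.

Finally take $U=X_{i+3}$ and $V\in V_1\cap\mathfrak k_0$ in \eqref{rel}. We get
$u_i(AV)=u_i(V)$ for all $i$. So $A$ is the identity on the generators of
$\mathfrak k_0$, and thus on $\mathfrak k_0$. As $A$ is unipotent on $L_0/\mathfrak k_0$, we have
$\det A=1$.
\end{proof}

Given an $\mathcal F$-group $K$, let $\mathfrak k$ be its real Lie algebra and choose
the $u_i$ rational. The group $G$ generated by $K$ and all $\exp X_i$, $\exp Y_i$
is a lattice in the group of $L$. The projection $L\to\mathfrak k$ induces a retraction
$G\to K$. This proves Theorem~\ref{exist}(2).

\begin{ex}\ \newline
(1) Taking $K$ trivial and $m=4$ gives a Lipschitz co-Hopfian $\mathcal F$-group of
class $3$ and rank $16$. The class cannot be lowered, because a nonzero Lie algebra
of class at most $2$ has dilations, and then Theorem~\ref{main}(1) applies.\newline
(2) Taking $m=7$ in \eqref{fil} gives a metabelian example with two generators and
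rank $9$. Nilpotent Lie algebras of dimension at most $6$ have positive gradings
(see~\cite{Cor}), so there is no nontrivial example of rank below $7$. Ranks $7$ and
$8$ are not settled here.
\end{ex}

\section{Preliminaries and proof of Theorem~\ref{main}}\label{proofs}

For $0\le s\le1$ let $N_s$ be the space $L$ with the Campbell--Hausdorff product
$*_s$ of $L_s$. We identify $N$ with $N_1$ and write $*=*_1$.
The product is polynomial in $s$ and in its arguments. The identity is $0$, the
inverse of $x$ is $-x$, and Lebesgue measure $\vol$ is a bi-invariant Haar measure.
For $s>0$ the map $\delta_s\co N\to N_s$ is an isomorphism. We use the same notation
for a second group $N'$ with Lie algebra $L'$.

Put $|x|=\max_j\|x_j\|^{1/j}$, where $x_j$ is the $V_j$-component of $x$.
By Guivarc'h~\cite{Gui}, $|(-x)*y|$ is comparable, up to multiplicative and additive
constants, to any left invariant Riemannian distance on $N$. Thus
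$f\co N\to N'$ is {\it coarsely Lipschitz} if and only if
\begin{equation}\label{lip}
|(-f(x))*f(y)|\le C|(-x)*y|+C
\end{equation}
for some $C$ and all $x,y$. On $N_0$ the quantity $|(-x)*_0y|$ is comparable to the
Carnot--Carath\'eodory distance. A curve that is Lipschitz for this distance is
horizontal, and so is determined by one of its points and its projection to
$V_1$; see~\cite{Pan}.

For a map $u\co N_s\to N_s'$ and $x\in N_s$, set
$u^x(y)=(-u(x))*_su(x*_sy)$. For $h\co N\to N'$ and $s>0$, set
$h_s=\delta_s\circ h\circ\delta_s^{-1}\co N_s\to N_s'$. Then
$(h^g)_s=(h_s)^{\delta_sg}$. If $h$ satisfies \eqref{lip}, then
\begin{equation}\label{lips}
|(-h_s(x))*_sh_s(y)|\le C|(-x)*_sy|+Cs.
\end{equation}

A compactly supported probability measure $\nu$ on $N'_s$ has a unique
{\it center of mass}, meaning a point $b$ with $\int(-b)*_sy\,d\nu(y)=0$.
Indeed, the $V'_j$-component of $(-b)*_sy$ is $y_j-b_j$ plus a polynomial in $s$ and
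the lower components of $b$ and $y$. We can therefore solve for $b_1,b_2,\dots$ in
turn. This shows that $b$ is a polynomial in $s$ and finitely many moments of $\nu$.
By uniqueness, the center of mass commutes with left translations.

Fix a smooth, even, compactly supported probability density $\chi$ on $L$.
For a locally bounded Borel map $u\co N_s\to N_s'$, let $S_su(x)$ be the center of
mass of the image of $\chi(y)\,dy$ under $y\mapsto u(x*_sy)$.

\begin{lem}\label{smooth}
The map $S_su$ is smooth. Let $\Theta_s(u)\co L\to L'$ be its derivative at $0$,
written in left invariant frames.\newline
{\rm(1)} On a compact set, $S_su$ and each of its derivatives are bounded in terms of
a bound for $u$ on a larger compact set, uniformly in $s\in[0,1]$.\newline
{\rm(2)} The derivative of $S_su$ at $x$, in left invariant frames, is
$\Theta_s(u^x)$.\newline
{\rm(3)} If $s_i\to0$ and $u_i$ converges locally uniformly to a graded homomorphism
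$A\co L_0\to L_0'$, then $\Theta_{s_i}(u_i)\to A$.
\end{lem}
\begin{proof}
The moments that determine $S_su(x)$ have the form
\[ \int P(u(y))\,\chi((-x)*_sy)\,dy \]
with $P$ a polynomial. Differentiating $\chi$ proves smoothness and (1). It also shows
that $\Theta_{s_i}(u_i)\to\Theta_0(A)$ in (3). The image of $\chi(y)\,dy$ under $A$ is
even, so its center of mass is $0$. Hence $S_0A=A$ and $\Theta_0(A)=A$.
Finally, (2) follows from the identity $S_s(u^x)(y)=(-u(x))*_sS_su(x*_sy)$.
\end{proof}

\begin{thm}\label{tangent}
Let $f\co N\to N'$ be a coarsely Lipschitz Borel map. There are a liftable graded
homomorphism $A\co L_0\to L_0'$, points $g_i\in N$ and numbers $s_i\to0$ such that
$(f^{g_i})_{s_i}\to A$ locally uniformly. Moreover:\newline
{\rm(1)} if $f$ is a quasi-isometry, then $A$ is an isomorphism;\newline
{\rm(2)} if $N=N'$, $\kappa>0$, and $\vol f^{-1}(E)\le\kappa^{-1}\vol E$ for all Borel sets
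$E$, then $|\det A|\ge\kappa$.
\end{thm}

\begin{proof}
{\it Step 1: an invariant measure.}
The maps $f^g$, $g\in N$, are uniformly bounded on compact sets. By
Lemma~\ref{smooth} and the identity at the end of its proof, $\tilde f=S_1f$ is at
bounded distance from $f$ and is Lipschitz for the Riemannian metrics.
Let $\Omega$ be the closure of $\{\tilde f^g: g\in N\}$ in the topology of locally uniform
convergence. It is compact and metrizable. Its elements fix $0$ and satisfy
\eqref{lip} with a common constant. The group $N$ acts continuously on $\Omega$, on the
right, by $h\mapsto h^g$. Since $N$ is amenable, there is an ergodic invariant
probability measure $\mu$ on $\Omega$.

{\it Step 2: convergence of the rescaled maps.}
This step is a special case of the results of~\cite{Aus, Can}, and we include a
proof. We claim that there is a graded homomorphism $A$ such that every sequence
$s_i\to0$ has a subsequence along which $h_{s_i}\to A$ locally uniformly for almost
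every $h$.

Let $\pi\co N'_s\to V_1'$ be the projection, which is a homomorphism for each $s$.
Put $c(h,g)=\pi h(g)$. Then $c(h,g*g')=c(h,g)+c(h^g,g')$. Hence
$g\mapsto\int c(h,g)\,d\mu(h)$ is a continuous homomorphism $N\to V_1'$.
Let $A_1$ be its restriction to $V_1$, which is linear.

Fix $X\in V_1$. By Birkhoff's theorem, $c(h,tX)/t$ converges almost everywhere as
$t\to+\infty$ to a function with mean $A_1X$. For $g\in N$ put $g_t=(-tX)*g*(tX)$.
The $V_j$-component of $g_t$ is $O(t^{j-1})$, so $|g_t|=o(t)$. Therefore
\[ c(h^g,tX)-c(h,tX)=c(h^{tX},g_t)-c(h,g)=o(t). \]
The limit function is thus $N$-invariant. By ergodicity it equals $A_1X$ almost
everywhere. Since $\mu$ is invariant, it follows that for fixed $x\in L$ and
$X\in V_1$,
\begin{equation}\label{incr}
\pi h_s(x*_sX)-\pi h_s(x)=s\,c\bigl(h^{\delta_s^{-1}x},X/s\bigr)\longrightarrow A_1X
\end{equation}
in measure as $s\to0$.

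Given $s_i\to0$, pass to a subsequence along which, for almost every $h$,
\eqref{incr} holds for all $(x,X)$ in a countable dense set. Fix such an $h$.
By \eqref{lips} and the Arzel\`a--Ascoli argument, every subsequence of $h_{s_i}$ has a
further subsequence that converges locally uniformly. Any limit
$F\co N_0\to N_0'$ is Lipschitz for the Carnot--Carath\'eodory distances, fixes $0$,
and satisfies $\pi F(x*_0X)=\pi F(x)+A_1X$ for all $x\in L$ and $X\in V_1$.
The curve $t\mapsto F(x*_0tX)$ is then horizontal, with projection
$\pi F(x)+tA_1X$. Hence
\[ F(x*_0X)=F(x)*_0A_1X. \]
Since $V_1$ generates $N_0$, the map $F$ is a homomorphism, commutes with dilations,
and is determined by $A_1$. So $F$ is a graded homomorphism $A$ that does not depend
on $h$ or on the subsequences. This proves the claim.

{\it Step 3: $A$ is liftable.}
For $0<s\le1$ and $\alpha\in\Lambda L'^*$ define
\[ T_s\alpha=\int_\Omega\Theta_s(h_s)^*\alpha\,d\mu(h). \]
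Regard $\alpha$ as a left invariant form on $N_s'$, so that its exterior derivative is
$d_s'\alpha$. Consider the smooth forms $(S_sh_s)^*\alpha$ on $N_s$, for $h\in\Omega$.
By Lemma~\ref{smooth}(2), the value of such a form at $\delta_sg$, in the left invariant
frame, is $\Theta_s((h^g)_s)^*\alpha$. Since $\mu$ is invariant,
\[ \int_\Omega (S_sh_s)^*\alpha\,d\mu(h) \]
is the left invariant form on $N_s$ given by $T_s\alpha$.

By \eqref{lips} and Lemma~\ref{smooth}(1), the integrands and their derivatives are
bounded on compact sets, uniformly in $h$ and $s$. So the exterior derivative commutes
with the integral. It also commutes with pullback, and therefore
$d_sT_s=T_sd_s'$. By Step~2, Lemma~\ref{smooth}(3) and bounded convergence, every
sequence $s_i\to0$ has a subsequence with $T_{s_i}\to A^*$. Hence $T_s\to A^*$, and $A$ is
liftable.

{\it Step 4: the remaining assertions.}
Choose $h\in\Omega$ and $s_i\to0$ with $h_{s_i}\to A$. Approximating $h$ on large balls
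gives $g_i\in N$ with $(\tilde f^{g_i})_{s_i}\to A$. The maps $f^{g}$ and $\tilde f^{g}$
differ pointwise by left and right factors that are uniformly bounded. After
rescaling these factors tend to $0$. So $F_i=(f^{g_i})_{s_i}$ also converges to $A$
locally uniformly.

If $f$ is a quasi-isometry, its lower distance bound passes to the limit, and $A$ is
injective. The same argument for a Borel quasi-inverse gives $\dim L'\le\dim L$.
This proves (1).

The hypothesis of (2) is preserved by translations and by conjugation with
$\delta_s$, so it holds for each $F_i$. If $\phi\ge0$ is continuous with compact
support, Fatou's lemma gives
\[ \int\phi\circ A\le\liminf_i\int\phi\circ F_i\le\kappa^{-1}\int\phi. \]
Taking $\phi(0)>0$, we see that $A$ is invertible and $|\det A|\ge\kappa$.
\end{proof}

For a quasi-isometry the maps $T_s$ are invertible when $s$ is small. So
Theorem~\ref{tangent}(1) recovers both Pansu's isomorphism $L_0\cong L_0'$ and Shalom's
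equality of Betti numbers. We need the compatibility between the two.

By a {\it tiling of volume $v$} we mean a countable partition of $N$ into Borel sets of
volume $v$ and of uniformly bounded Riemannian diameter. We give the set of tiles a
metric by choosing a point in each tile.

\begin{lem}\label{tiles}
Let $L$ be volume rigid. If there is an injective coarsely Lipschitz map from a tiling
of volume $v_1$ to a tiling of volume $v_2$, then $v_1\ge v_2$.
\end{lem}
\begin{proof}
Map each tile of the first tiling to its image tile by a Borel map that carries
normalized volume to normalized volume. This defines a coarsely Lipschitz Borel map
$f\co N\to N$. By injectivity, $\vol f^{-1}(E)\le(v_1/v_2)\vol E$ for all Borel sets $E$.
Theorem~\ref{tangent}(2) gives a liftable automorphism $A$ with
$v_2/v_1\le|\det A|=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $P_i$ be a relatively compact Borel fundamental domain for $G_i$. The sets $gP_i$,
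$g\in G_i$, form a tiling of volume $v_i$. The word metric on $G_i$ is bi-Lipschitz
equivalent to the metric induced from $N$.

We first recall a standard matching argument (cf.~\cite{Why, DKLL}), valid for any
$L$. Join $g_1\in G_1$ to $g_2\in G_2$ when $g_1P_1$ meets $g_2P_2$. The resulting graph
is locally finite, and adjacent points are a bounded distance apart. If $v_1\ge v_2$,
any $k$ tiles of the first tiling meet at least $k$ tiles of the second. By Hall's
marriage theorem there is an injection $G_1\to G_2$ along edges, and it is Lipschitz.
If $v_1=v_2$, there are such injections in both directions. The Schr\"oder--Bernstein
construction then gives a bijection along edges, which is bi-Lipschitz.

To prove (1), note that $\operatorname{Aut}(L)$ has finitely many components. So if
$|\det|$ is nontrivial, it takes every positive value. Some automorphism of $N$
therefore carries $G_1$ to a lattice of covolume $v_2$, and the previous paragraph
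applies.

In (2), the ``if'' statements have just been proved, and the ``only if'' statements
follow from Lemma~\ref{tiles}. A proper subgroup of a lattice $G$ in $N$ lies in a
proper subgroup $H$ of finite index, because subgroups of polycyclic groups are closed
in the profinite topology. The covolume of $H$ exceeds that of $G$. So there is no
injective Lipschitz map $G\to H$, and $G$ is Lipschitz co-Hopfian.
\end{proof}

\section{Quasi-isometric groups and Jacobians}\label{sec: qi}

Der\'e~\cite{Der2} has conjectured that the existence of a self-embedding with
finite index image, whose iterated images have finite intersection, is a
quasi-isometry invariant. For our examples the co-Hopf property itself holds
throughout the quasi-isometry class.

\begin{cor}
Let $G$ be a nontrivial $\mathcal F$-group with volume rigid Lie algebra. Then every
finitely generated group $\Gamma$ quasi-isometric to $G$ is Lipschitz co-Hopfian, and
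in particular co-Hopfian.
\end{cor}
\begin{proof}
By Gromov's theorem~\cite{Gro}, $\Gamma$ has a finite index subgroup $\Gamma_0$ that is a
lattice in a simply connected nilpotent Lie group $N'$. By Theorem~\ref{tangent}(1),
there is a liftable isomorphism between the two graded Lie algebras. It conjugates
liftable automorphisms to liftable automorphisms, so the Lie algebra of $N'$ is
volume rigid.

Write $\Gamma=\bigsqcup_{j=1}^q\Gamma_0t_j$. Split a relatively compact Borel fundamental
domain for $\Gamma_0$ into Borel sets $P_1,\dots,P_q$ of equal volume $v$. Assign the tile
$gP_j$ to the element $gt_j$, where $g\in\Gamma_0$. This is a bijective quasi-isometry
from $\Gamma$ to a tiling of volume $v$.

Let $H\le\Gamma$ have finite index $k$, and write $\Gamma=\bigsqcup_{l=1}^kHr_l$. Assign to
$g\in H$ the union of the tiles of $gr_1,\dots,gr_k$. This is a bijective quasi-isometry
from $H$ to a tiling of volume $kv$. By Lemma~\ref{tiles}, an injective Lipschitz map
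$\Gamma\to H$ exists only if $k=1$. Since $\Gamma$ is virtually polycyclic, every proper
subgroup lies in a proper subgroup of finite index, and the claim follows.
\end{proof}

In Euclidean space, a density that is not the Jacobian of a bi-Lipschitz map has to be
built with some care~\cite{BK1, McM}. In our groups a constant will do.

\begin{cor}
Let $L$ be volume rigid, and give $N$ a left invariant Riemannian metric.
If an injective Lipschitz map $N\to N$ has Jacobian of absolute value at least
$\kappa$ almost everywhere, then $\kappa\le1$. In particular, no constant $\kappa>0$ other
than $1$ is the absolute Jacobian of a bi-Lipschitz homeomorphism of $N$.
\end{cor}
\begin{proof}
For $\kappa>0$ the area formula gives the hypothesis of Theorem~\ref{tangent}(2), so
$\kappa\le1$. For the second statement, apply the first to the homeomorphism and to its
inverse.
\end{proof}

\begin{rmk}
Let $G$ be as in Theorem~\ref{exist}, and let $H$ be a proper subgroup of finite index.
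Then $G$ and $H$ are not bi-Lipschitz equivalent. So by~\cite{MST} they have no
continuously orbit equivalent free actions on a Cantor set. On the other hand,
$G\times\Z$ and $H\times\Z$ are bi-Lipschitz equivalent by Theorem~\ref{main}(1).
\end{rmk}

\begin{rmk}
The two parts of Theorem~\ref{main} do not give a complete classification, because a
liftable automorphism of $L_0$ need not be induced by an automorphism of $L$.
I do not know whether the conclusion of part (2) holds whenever all automorphisms of
$L$ have determinant $\pm1$. In particular, I do not know it for all the
characteristically nilpotent Lie algebras considered in~\cite{Bel}.
\end{rmk}

\end{document}
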